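# Dimension estimates for singular times in the supercooled Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how often the free boundary in the one-phase supercooled Stefan problem can be singular. We prove that, in every space dimension, the times at which a singular point occurs in a given compact set have upper Minkowski dimension zero. As a consequence, the interface is a smooth hypersurface outside a set of times of Hausdorff dimension zero. For solutions of the parabolic obstacle problem with no monotonicity in time, we obtain the same conclusion for all singular points whose blow-up depends on time.

## 1. Introduction

We consider continuous distributional solutions of the parabolic obstacle problem
$$
\Delta w-\partial_t w=\chi_{\{w>0\}},\qquad w\ge 0\qquad\text{in }\Omega, \tag{1.1}
$$
where $\Omega\subset\mathbb R^n\times\mathbb R$ is open and $n\ge1$. Our main interest is in solutions satisfying
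$$
\partial_t w<0\qquad\text{in }\{w>0\}. \tag{1.2}
$$
Problem (1.1)–(1.2) is the integrated form of the supercooled Stefan problem (see [EKM]). The set $\{w>0\}$ is occupied by liquid at the negative temperature $\partial_tw$, and $\{w=0\}$ is the growing ice. The opposite sign in (1.2) gives the classical melting problem.

The free boundary $\partial\{w>0\}$ is smooth outside a closed singular set, by the work of Caffarelli [C], Kinderlehrer and Nirenberg [KN], and Caffarelli, Petrosyan and Shahgholian [CPS]. For the melting problem, Figalli, Ros-Oton and Serra [FRS] showed that the singular times have Hausdorff dimension zero if $n=2$ and at most $1/2$ if $n=3$. Colombo [Co] obtained smoothness at almost every time for $n=4$. Recently Long [L] proved that the singular times of the melting problem have Hausdorff and packing dimension zero for all $n$.

The supercooled problem is unstable, and less is known about it. Ice can nucleate, and an open set can freeze in an instant. The regularity theory in arbitrary dimension is due to Engelstein, Kim and Munoz [EKM]. They split the singular set into a part of parabolic Hausdorff dimension at most $n-1$ and a jump part that occurs on a zero-dimensional set of times. This bounds the dimension of the singular times by $(n-1)/2$, which is no restriction once $n\ge3$.

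Our aim is to replace this bound by zero. To state the results, let $\mathcal P$ be the set of polynomials
$$
p(x,t)=\tfrac12\,x\cdot Ax-mt,\qquad A=A^T\ge0,\quad m\ge0,\quad \operatorname{tr}A+m=1 .
$$
A free boundary point $z$ is *singular* if $r^{-2}w(z+(rx,r^2t))$ converges on $\{t\le0\}$, as $r\to0$, to a polynomial $p_z\in\mathcal P$. We write $A_z,m_z$ for its coefficients, $\Sigma$ for the set of singular points, and $\pi(x,t)=t$. Our first main result is:

**Theorem 1.1.** *Let $n\geq1$ and let $w$ satisfy (1.1)–(1.2). For every compact set $K\subset\Sigma$, the set $\pi(K)$ has upper Minkowski dimension zero. In particular,*
$$\dim_{\mathcal H}\pi(\Sigma)=0,$$
*and at each time outside $\pi(\Sigma)$ the free boundary is empty or a $C^\infty$ hypersurface.*

Condition (1.2) is needed only at points where $m_z$ vanishes. Without it we have:

**Theorem 1.2.** *Let $w$ satisfy (1.1), and put $\Sigma_+=\{z\in\Sigma:m_z>0\}$. For every compact $K\subset\Sigma_+$, the set $\pi(K)$ has upper Minkowski dimension zero. In particular $\dim_{\mathcal H}\pi(\Sigma_+)=0$.*

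**Remark 1.3.** The solution $w=x_n^2/2$ is singular at all times. Thus $\Sigma_+$ cannot be replaced by $\Sigma$ in Theorem 1.2, and the inequality in (1.2) has to be strict.

The main difficulty is that $w$ need not have a higher order polynomial expansion at a singular point. Iterated logarithms appear already in one dimension [HV]. We therefore use polynomials in the *base point* $z$ rather than in the variable $y$ of $w(z+y)$.

We first show that the translates $w(z+\cdot)$ based at nearby singular points stay close at all scales. Next we show that their free boundaries are smooth, with an arbitrarily small power loss, in a backward region wider than any paraboloid. The use of such regions goes back to the study of the top stratum in [FRS]. In this region the distance from $z\mapsto w(z+y)$ to the polynomials of a fixed degree is a subcaloric function of $y$. An identity near the free boundary shows that this distance gains a small factor whenever the degree is multiplied by a fixed number. Iteration then reduces the problem to a quantitative Sard lemma for polynomials, in the spirit of Yomdin [Y].

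Our results are interior ones, and they do not decide whether the singular times are locally finite.

The paper is arranged as follows. Section 2 collects known facts and states a key covering estimate, Theorem 2.3. In Section 3 we rule out the blow-up $x_n^2/2$ under (1.2). Section 4 contains the polynomial approximation, Proposition 4.1. In Section 5 we prove Theorem 2.3 and deduce Theorems 1.1 and 1.2.

## 2. Preliminaries and a key result

### 2.1. Some basic properties of solutions

Put $\mathcal H=\Delta-\partial_t$, $Q_r=B_r\times(-r^2,r^2)$ and $Q_r^-=B_r\times(-r^2,0]$. Their translates are $Q_r(z)$ and $Q_r^-(z)$. For $z=(x,t)$, we write $|z|$ for the Euclidean norm and $\|z\|=|x|+|t|^{1/2}$. The symbols $\nabla$ and $D^j$ refer to space derivatives. A *half-space solution* is a function $\frac12(x\cdot e)_+^2$ with $|e|=1$.

**Lemma 2.1.** *Let $w$ solve (1.1).*

1) *$D^2w$ and $\partial_tw$ are locally bounded. Moreover $\sup_{Q_r^-(z)}w\ge c_nr^2$ whenever $z\in\overline{\{w>0\}}$ and $Q_r^-(z)\Subset\Omega$.*

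2) *At a free boundary point outside $\Sigma$, the blow-ups are half-space solutions. The set $\Sigma$ is relatively closed, and $z\mapsto p_z$ is continuous. The convergence to $p_z$ in $Q_1^-$ is uniform for $z$ in compact subsets of $\Sigma$.*

3) *Let $W$ solve (1.1) in $\mathbb R^n\times(-\infty,0]$, with $D^2W$ and $\partial_tW$ bounded, $W(0)=0$, and $\sup_{Q_r^-}W\ge c_nr^2$ for all $r$. Then either $W\in\mathcal P$, or the blow-ups of $W$ at $0$ are half-space solutions.*

4) *Given $M$, there are $\varepsilon_0,c_0>0$ and constants $C_j$ with the following property. Suppose that $|D^2w|+|\partial_tw|\le M$ in $Q_r$, and that $w$ is within $\varepsilon_0r^2$ of a half-space solution in $Q_r^-$. Put $R=c_0r$. Then, after a rotation,*
$$\{w>0\}\cap Q_R=\{x_n>g(x',t)\}\cap Q_R,$$
*where $g$ is smooth, $|g|\le R/10$ and $|\nabla g|\le1/10$. In this set $w$ is smooth up to the graph, and*
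$$
|D^2w-e_n\otimes e_n|\le\tfrac1{10},\qquad |D^jw|\le C_jR^{2-j}\quad(j\ge2).
$$

Parts 1) and 4) come from [CPS]. The higher derivative bounds are those given by the hodograph and Schauder argument of [KN], as used there. Part 2) is in [CPS, B, LM]; the continuity and uniformity follow from the Monneau monotonicity formula.

Part 3) follows from the Weiss monotonicity formula and the classification of homogeneous solutions in [CPS]. The nonzero homogeneous solutions are the half-space solutions and the members of $\mathcal P$, and the latter share the larger Weiss energy. A polynomial blow-up therefore forces the energy of $W$ to be constant, so that $W$ is homogeneous.

When the conclusion of part 4) holds for $w(y+\cdot)$, we say that $w$ is *flat about $y$ at scale $R$*.

We need two further elementary facts. On a compact subset of $\Omega$, part 1) and $w\geq 0$ give $|\nabla w|\le C\sqrt w$. Hence $w>0$ in $Q_{2r}(y)$ for $r\le c\sqrt{w(y)}$, and interior estimates give
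$$
|D^j\partial_t^iw|\le C_{i,j}\,r^{2-j-2i}\quad\text{in }Q_r(y),\qquad j+2i\ge2 . \tag{2.1}
$$
Next, if $\psi$ is the difference of two solutions, then $|\psi|$ is subcaloric, that is, $\mathcal H|\psi|\ge0$. Therefore
$$
\|\psi\|_{L^\infty(Q_r^-)}\le C_n\,r^{-n-2}\int_{Q_{2r}^-}|\psi| . \tag{2.2}
$$
Taking difference quotients shows that (2.2) also holds for every space-time directional derivative $\psi$ of a solution.

### 2.2. Admissible sets of singular points

**Definition 2.2.** A compact set $K\subset\Sigma$ is *admissible* if there is $c_*>0$ such that each $z\in K$ satisfies at least one of the following conditions:

- **(A)** $m_z\ge c_*$.
- **(B)** $w$ satisfies (1.2), and at least two eigenvalues of $A_z$ are $\ge2c_*$.

Both main results will be derived from the next estimate.

**Theorem 2.3.** *Let $w$ solve (1.1), let $K$ be admissible, and let $0<\varepsilon<1/20$. There is $C>0$ such that, for all small $\delta>0$, the set $\pi(K)$ can be covered by at most $C\delta^{-30(n+1)\varepsilon}$ intervals of length $C\delta^{1-\varepsilon}$.*

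## 3. Excluding stationary blow-ups of rank one

To know that all compact subsets of $\Sigma$ are admissible under (1.2), we need the following fact.

**Proposition 3.1.** *If $w$ satisfies (1.1)–(1.2), then no singular point has a blow-up of the form $\frac12(x\cdot e)^2$.*

We use Caffarelli's barrier argument. It is applied in [FRS] to bound the negative part of $D^2w$ by the temperature in the melting problem, and Step 1 below follows that idea. Put $\theta_0=1/(4(2n+1))$.

**Lemma 3.2.** *Let $g$ be continuous and supercaloric in $Q_r^-\cap\{w>0\}$, with $\liminf g\ge0$ at the free boundary. If $g\ge w-\theta_0r^2$ in that set, then $g\ge w$ in $Q_{r/2}^-\cap\{w>0\}$.*

*Proof.* Fix $(x_1,t_1)$ in the latter set. The function
$$g-w+\frac{|x-x_1|^2+t_1-t}{2n+1}$$
is supercaloric in $Q^-_{r/2}(x_1,t_1)\cap\{w>0\}$ and nonnegative on the parabolic boundary. Apply the maximum principle and evaluate at $(x_1,t_1)$. ∎

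**Proof of Proposition 3.1.** Suppose that $0\in\Sigma$ and $p_0=x_n^2/2$. Write $x=(x',x_n)$, let $\Delta'$ be the Laplacian in $x'$, and set
$$v=w-\tfrac12x_n^2,\qquad \eta=-\partial_tw,\qquad \chi=\chi_{\{w=0\}},$$
with $\eta=0$ on $\{w=0\}$. Then, almost everywhere,
$$
\mathcal Hv=-\chi,\qquad -\partial_{nn}v=\chi+\eta+\Delta'w . \tag{3.1}
$$

*Step 1: semiconvexity.* For $i<n$, let $\delta^2_{i,\tau}w$ be the centered second difference quotient in the direction $e_i$ with step $\tau$. Let $\phi$ be one of these quotients or $\pm\partial_nw$. Then $\phi$ is supercaloric in $\{w>0\}$, nonnegative on $\{w=0\}$, and bounded independently of $\tau$.

Fix a small cylinder $Q_r^-$ and choose $b>0$ with $b|\phi|\le\theta_0r^2/2$. By (1.2), $\eta$ has a positive lower bound where $w\ge\theta_0r^2/2$. So Lemma 3.2 applies to $C\eta+b\phi$ for large $C$. We obtain, for some $r_*>0$,
$$
|\partial_nw|\le C\eta,\qquad \delta^2_{i,\tau}w\ge-C\eta\qquad\text{in }Q_{r_*}^- . \tag{3.2}
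$$
Let $a_i$ be the infimum of all $a\ge0$ for which there is a cylinder $Q_r^-$ in which $\delta^2_{i,\tau}w+a\eta\ge0$ for all sufficiently small $\tau$.

*Step 2: Gaussian estimates.* Let $\Gamma=(4\pi|t|)^{-n/2}e^{-|x|^2/(4|t|)}$ for $t<0$. Put $\kappa=1/(2n)$ and $T=\partial_{nn}-\kappa\Delta'$. Then
$$T\Gamma\le\frac{x_n^2-\kappa|x'|^2-|t|}{4t^2}\,\Gamma .$$
Since $v=o(|x|^2+|t|)$ for $t\leq0$, we may decrease $r_*$ so that $T\Gamma\le0$ on $\{w=0\}\cap Q^-_{r_*}$.

Let $\xi\geq0$ be a radial cutoff in $B_{r_*}$ that equals one on $B_{r_*/2}$. Below, $\mathcal O$ denotes a term of size $O(e^{-c/|t|})$. By (3.1),
$$\frac{d}{dt}\int v\,\xi\,\Phi\,dx=\int\chi\,\xi\,\Phi\,dx+\mathcal O\qquad\text{for }\Phi=\Gamma\text{ and }\Phi=T\Gamma .$$
In both cases $\int v\xi\Phi\,dx\to0$ as $t\uparrow0$. We integrate up to time zero, move $T$ onto $v$, and use (3.1). This gives, for a.e. $t$,
$$
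\int v\,\xi\Gamma\le\mathcal O,\qquad \int\big(\chi+\eta+(1+\kappa)\Delta'w\big)\,\xi\Gamma\le\mathcal O . \tag{3.3}
$$

The first inequality in (3.2) yields $I(t):=\int\eta\,\xi\Gamma\ge c|t|^{1/2}$ for small $|t|$. If all $a_i$ vanish, or if $n=1$, then $\Delta'w\ge-\eta/4$ near the origin, which contradicts (3.3). So we may assume that $n\geq2$ and $a:=a_1>0$.

Combining (3.1)–(3.3), we also get
$$
\int\Big(\chi+|\partial_{nn}v|+\sum_{i<n}|\partial_{ii}w|\Big)\xi\Gamma\le CI(t). \tag{3.4}
$$
Let $\bar v$ be the even part of $v$ in $x_n$. Then
$$
\bar v(x,t)-w(x',0,t)=\frac12\int_{-|x_n|}^{|x_n|}(|x_n|-|s|)\,\partial_{nn}v(x',s,t)\,ds . \tag{3.5}
$$
By (3.4) and Fubini's theorem, the right side has norm at most $C|t|I(t)$ in $L^1(B_{r_*/2},\Gamma dx)$. Since $w(x',0,t)\ge0$, the first inequality in (3.3) implies
$$
\int_{B_{r_*/2}}\big(|\bar v|+w(x',0,t)\big)\Gamma\le C|t|I(t). \tag{3.6}
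$$

*Step 3: blow-up.* Let $\omega(r)=\|\eta\|_{L^\infty(Q_r^-)}$. As $\omega(r)\ge cr$, there are $r_k\to0$ such that, with $\omega_k=\omega(r_k)$,
$$\omega(sr_k)\le2s^{3/2}\omega_k\qquad\text{for }1\le s\le r_*/r_k .$$
Let $w_k=r_k^{-2}w(r_kx,r_k^2t)$. Define $\eta_k$, $\mu_k$ and $q_k$ by evaluating $\eta/\omega_k$, $\chi/\omega_k$ and $\bar v/(r_k^2\omega_k)$ at $(r_kx,r_k^2t)$.

By (3.4) and (3.6), along a subsequence we have the following limits in the sense of measures on $\{t<0\}$:
$$\eta_k\to\eta_\infty,\qquad \mu_k\to\mu\ge0,\qquad q_k\to q,$$
$$\omega_k^{-1}w_k(x',0,t)\to f\ge0,\qquad \omega_k^{-1}\partial_{11}w_k+a\eta_k\to h\ge0 .$$
The measure $\mu$ is supported on $\{x_n=0\}$. Away from this plane, $\eta_\infty$, $q$ and $h$ are caloric and the convergence to them is smooth. We have $0\le\eta_\infty\le2s^{3/2}$ in $Q_s^-$ for $s\ge1$, and $\eta_\infty\not\equiv0$ by (2.2). Also,
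$$
\mathcal Hq=-\mu,\qquad \partial_tq=-\bar\eta_\infty,\qquad \mathcal Hh=(a\partial_t-\partial_{11})\mu, \tag{3.7}
$$
where the bar again denotes the even part. Finally, (3.4) and (3.5) show that $q(\cdot,x_n,\cdot)\to f$ in distributions as $x_n\to0$.

*Step 4: $h$ vanishes on one side of the plane.* Otherwise $h$ is positive at a point on each side. Choose $s\le1$ so that both points lie before time $-2s^2$. For $0<\sigma<a$, the function $\omega_k^{-1}\partial_{11}w_k+(a+\sigma)\eta_k$ is nonnegative in any given cylinder $Q_R^-$ once $k$ is large. By Harnack's inequality, it is at least $b_0$ on
$$G_k=Q_s^-\cap\{w_k\ge\theta_0s^2/2\}$$
for large $k$, with $b_0>0$ independent of $\sigma$ and $k$.

Take $\sigma$ small, then $k$ large, and then $\tau$ small. The function
$$g=\omega_k^{-1}\delta^2_{1,\tau}w_k+(a-\sigma)\eta_k$$
satisfies $g\ge b_0/2$ on $G_k$ and $g\ge-2\sigma\ge-\theta_0b_0/4$ in $Q_s^-$. Since $w_k\le s^2$ there, Lemma 3.2 applies to $2s^2g/b_0$. Thus $g\ge0$ in $Q^-_{s/2}$ for all small $\tau$, contrary to the definition of $a$.

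*Step 5: conclusion.* By (3.7), $\mathcal Hh$ is even in $x_n$. So the odd part of $h$ is caloric across the plane and vanishes on it. By Step 4, the even part $\partial_{11}q-a\partial_tq$ then also tends to zero as $x_n\to0$. Hence
$$\partial_{11}f=a\,\partial_tf\le0 .$$
A nonnegative concave function on a line is constant. Applying this to mollifications of $f$, we find $\partial_tf=0$.

Thus $\bar\eta_\infty$ has zero trace on the plane. Odd reflection and Liouville's theorem give $\bar\eta_\infty=\beta|x_n|$ with $\beta>0$. Now (3.7) yields $\partial_t\mu=2\beta\,\delta_{\{x_n=0\}}$ on the whole time interval $(-\infty,0)$. This is incompatible with $\mu\ge0$. ∎

## 4. Approximating translates of solutions

In this section $K$ is admissible and $0<\varepsilon<1/20$. Constants may depend on $w$, $K$ and $\varepsilon$, but not on base points or scales. Our goal is the following result.

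**Proposition 4.1.** *There are $k\in\mathbb N$ and $c,C,\delta_0>0$ with the following property. For each $z_0\in K$ and $0<\delta<\delta_0$, there is a polynomial $P(x,t)$ of degree at most $k$ such that*
$$
|P|+|\nabla P|\le C\delta,\qquad|\partial_tP|\ge c\,\delta^{\varepsilon}\qquad\text{on }K\cap\{|z-z_0|\le\delta^{30\varepsilon}\}.
$$

Let $\varepsilon_1>0$ be a small number, depending only on $n,\varepsilon,c_*$, to be fixed in Lemmas 4.2–4.4. By Lemma 2.1 there is $r_0\in(0,1)$ such that the union of the cylinders $Q_{4r_0}(z_0)$, $z_0\in K$, is compactly contained in $\Omega$, and
$$
|w(z_0+\cdot)-p_{z_0}|\le\tfrac12\varepsilon_1r^2\quad\text{in }Q_r^-,\qquad 0<r\le r_0,\ z_0\in K. \tag{4.1}
$$
In the statements below, an arbitrary $z_0\in K$ has been moved to the origin, and $p=p_{z_0}$. For $0\le\rho<r_0$, we call $z\in Q_{r_0}$ *$\rho$-close* if
$$|w(z+\cdot)-p|\le\varepsilon_1r^2\quad\text{in }Q_r^-\qquad\text{for all }\rho<r\le r_0 .$$
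Since $z\mapsto p_z$ is uniformly continuous on $K$, all points of $K$ within a fixed distance of the origin are $0$-close.

The first step compares two translates at all scales. The proof is a compactness version of the usual three-annulus argument.

**Lemma 4.2.** *If $z$ is $\rho$-close, then*
$$
\sup_{Q_r^-}|w(z+\cdot)-w|\le C\big(|z|\,r^{2-\varepsilon}+\rho^{1-\varepsilon}r^{1+\varepsilon}\big),\qquad\rho<r\le r_0 .
$$

*Proof.* It suffices to treat $\rho>0$. The function $d=w(z+\cdot)-w$ is continuous and $|d|$ is subcaloric. Moreover, $d$ is caloric in $Q_r^-\cap\{p>\varepsilon_1r^2\}$ for $\rho\le r\le r_0$. We claim that, if $\varepsilon_1$ is small, these properties alone imply
$$
N(r):=\sup_{Q_r^-}|d|\le C\,\Phi(r),\qquad\Phi(r):=N(r_0)\Big(\frac r{r_0}\Big)^{2-\varepsilon}+N(\rho)\Big(\frac r\rho\Big)^{1+\varepsilon},
$$
with $C$ and $\varepsilon_1$ independent of $\rho$ and $r_0$. The lemma follows, because $N(r_0)\le C|z|$ and $N(\rho)\le2\rho^2$.

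Rescale so that $r_0=1$, and suppose the claim fails. Then there are $d_j,p_j,\rho_j$, with $\varepsilon_1$ replaced by $1/j$, such that $N_j/\Phi_j$ has a maximum of at least $j$ at some $r_j\in[\rho_j,1]$. In particular, $r_j\to0$ and $N_j(\rho_j)\le N_j(r_j)/j$. The functions $\tilde d_j=d_j(r_jx,r_j^2t)/N_j(r_j)$ satisfy
$$\sup_{Q_1^-}|\tilde d_j|=1,\qquad\sup_{Q_s^-}|\tilde d_j|\le\max\{s^{1+\varepsilon},s^{2-\varepsilon}\}\quad\text{for }\rho_j/r_j\le s\le1/r_j .$$

Along a subsequence, $p_j\to p_\infty$, and $\tilde d_j$ converges to a caloric function $d_\infty$ in $\{p_\infty>0,\ t<0\}$. By (A) or (B), the remaining part of $\{t<0\}$ is empty, or is the product of the time interval with a subspace of codimension at least two. Such a set is removable for locally bounded caloric functions. The growth bound then forces $d_\infty$ to be an affine function of $x$.

After passing to a further subsequence, there are two cases. If $\rho_j/r_j\to0$, then $d_\infty=O(s^{1+\varepsilon})$ in $Q_s^-$ as $s\to0$. If $\rho_j/r_j$ stays away from zero, then $d_\infty$ vanishes on a cylinder. In both cases $d_\infty=0$. Bounded convergence and the mean value inequality now give $1\le C\int_{Q_2^-}|\tilde d_j|\to0$, a contradiction. ∎

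In case (B), rotate coordinates so that $p\ge c_*|x''|^2$ for $t\leq0$, where $x''=(x_1,x_2)$. In both cases put $y_r=(re_1,-r^2)$.

**Lemma 4.3.** *If $z$ is $0$-close and $0<r\le r_0/4$, then*
$$w(z+y_r)\ge cr^2,\qquad|\partial_tw(z+y_r)|\ge cr^\varepsilon .$$

*Proof.* The first bound follows from $p(y_r)\ge c_*r^2$. In case (A), interior estimates for $w(z+\cdot)-p$ give $|\partial_tw(z+y_r)|\ge c_*-C\varepsilon_1\ge c_*/2$.

In case (B), let $\eta=-\partial_tw(z+\cdot)$, and for a small $\vartheta\in(0,1/2)$ put
$$\mu(r)=\inf\{\eta(x,t):(x,t)\in Q_r^-,\ |x''|\ge\vartheta r\}.$$
Let $H$ be caloric in $Q_1^-$ with continuous boundary values in $[0,1]$, equal to one for $|x''|\le\vartheta$ and to zero for $|x''|\ge2\vartheta$. Then $H\to0$ uniformly in $Q^-_{1/2}$ as $\vartheta\to0$. We can therefore choose first $\vartheta$ and then $\tau<\vartheta/2$ such that
$$\beta:=1-H-\frac{\log|x''|}{\log\tau}\ge2^{-\varepsilon}\qquad\text{in }Q^-_{1/2}\cap\{|x''|\ge\vartheta/2\}.$$

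If $\varepsilon_1<c_*\tau^2/2$, then $\eta(rx,r^2t)$ is positive and caloric in $Q_1^-\cap\{|x''|>\tau\}$. By the maximum principle it is at least $\mu(r)\beta$ there. Hence $\mu(r/2)\ge2^{-\varepsilon}\mu(r)$. Finally, $\mu(r_0)\ge c$ by (1.2), since the points involved lie in a fixed compact subset of $\{w>0\}$. Iteration proves the lemma. ∎

We next show that a point cannot look singular at much smaller scales unless its time coordinate is very small.

**Lemma 4.4.** *Let $z=(\xi,\tau)$ with $\ell=\|z\|$ small. If $z$ is $\ell^{1+8\varepsilon}$-close, then $|\tau|\le C\ell^{2+2\varepsilon}$.*

*Proof.* Let $d=w(z+\cdot)-w$. By Lemma 4.2,
$$
\sup_{Q_s^-}|d|\le C\ell^{4\varepsilon}s^2\qquad\text{for }\ell\le s\le r_0 . \tag{4.2}
$$
Put $\psi=\xi\cdot\nabla w+\tau\partial_tw$ and $\Psi(s)=\|\psi\|_{L^\infty(Q_s^-)}$. For $\theta\in(0,1)$ and $s\le r_0/4$, let
$$G=Q_{2s}^-\cap\{p\ge\theta s^2,\ t\le-\theta s^2\}.$$
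The relative measure of $Q_{2s}^-\setminus G$ tends to zero with $\theta$, uniformly in $p\in\mathcal P$.

Suppose $\varepsilon_1\le\theta/4$. Then $w\ge\theta s^2/2$ on $G$, so $\psi$ is caloric in $Q_{c\sqrt\theta s}(y)\subset Q_{4s}^-$ for each $y\in G$. If $\ell/s$ is small, we have $d(y)=\int_0^1\psi(y+hz)\,dh$, and interior estimates give
$$|\psi(y)|\le|d(y)|+C_\theta\,\frac\ell s\,\Psi(4s),\qquad y\in G.$$
We insert this and (4.2) into (2.2), bounding $|\psi|$ by $\Psi(4s)$ outside $G$. Choosing $\theta=\theta(n)$ small and then $C'$ large, we obtain
$$\Psi(s)\le C\ell^{4\varepsilon}s^2+\tfrac1{32}\Psi(4s)\qquad\text{for }C'\ell\le s\le r_0/4 .$$

Since $\Psi(r_0)\le C\ell$, iteration gives $\Psi(\ell)\le C\ell^{2+4\varepsilon}$. Evaluate $\psi$ at $y_r$ with $r=\ell^2$. At that point $|\xi\cdot\nabla w|\le C\ell^3$, while $|\partial_tw|\ge c\ell^{2\varepsilon}$ by Lemma 4.3. The bound for $\tau$ follows. ∎

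This gives regularity in the region $|t|\ge\|(x,t)\|^{2+\varepsilon}$. To express the free boundary condition, we use the vector field $X=\nabla w\cdot\nabla$ and the quantities
$$\mathcal R_J=(X-J)\cdots(X-3)(X-2)w,\qquad J\ge2 .$$

**Lemma 4.5.** *Let $y=(x,t)$ satisfy $w(y)>0$ and $|t|\ge\ell^{2+\varepsilon}$, where $\ell=\|y\|$ is sufficiently small. Let $0<\lambda\le\ell^{1+9\varepsilon}$. Then*
$$
|D^jw(y)|\le C_j\lambda^{2-j}\qquad(j\ge2). \tag{4.3}
$$
*If also $w(y)\le\lambda^2$, then*
$$
|\mathcal R_J(y)|\le C_J\lambda^2\big(\sqrt{w(y)}/\lambda\big)^{J+1}, \tag{4.4}
$$
*and $w(\cdot,t)\ge w(y)$ on a cone $\{x+h\nu:0\le h\le\lambda,\ |\nu|=1,\ \nu\cdot e\ge1/2\}$ for some unit vector $e$.*

*Proof.* If $w(y)>\ell^{2+18\varepsilon}$, only (4.3) is asserted, and it follows from (2.1). So assume $w(y)\le\ell^{2+18\varepsilon}$. We claim that $w$ is flat about $y$ at some scale $R\ge4\ell^{1+9\varepsilon}$.

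Suppose this fails along a sequence of base points and points $y$ with $\ell\to0$. Let $\rho$ be the least number for which $y$ is $\rho$-close. Since $|w(y+\cdot)-w|\le C\ell r$ in $Q_r^-$ for $\ell\le r\le r_0$, (4.1) gives $\rho\le C\ell$. Lemma 4.4 gives $\rho>\ell^{1+8\varepsilon}$. By minimality,
$$\sup_{Q_\rho^-}|w(y+\cdot)-p|=\varepsilon_1\rho^2 .$$

Along a subsequence, $p\to p_\infty\in\mathcal P$, and the parabolic rescalings of $w(y+\cdot)$ by $\rho$ converge to an ancient solution $W$. Since $0<w(y)=o(\rho^2)$, this solution satisfies the hypotheses of Lemma 2.1, part 3). The rescalings of $w$ about the base points converge to $p_\infty$. Lemma 4.2 and $\ell\rho^{-\varepsilon}\to0$ therefore give
$$\sup_{Q_1^-}|W-p_\infty|=\varepsilon_1,\qquad\sup_{Q_s^-}|W-p_\infty|\le Cs^{1+\varepsilon}\quad(s\ge1).$$
Hence $W\notin\mathcal P$, and $W$ has a half-space blow-up. By part 4), $w$ is flat about $y$ at scale $c\rho$ along the subsequence, for a fixed $c>0$. This contradiction proves the claim.

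Estimate (4.3) follows from flatness. In the flat coordinates, put $\phi=x_n-g(x',t)$. Integrating $D^2w$ vertically from the graph gives
$$|\nabla w-\phi\,e_n|\le\phi/10,\qquad w\ge\tfrac9{20}\phi^2 .$$
The first inequality shows that $w$ increases in the directions $\nu$ with $\nu_n\ge1/2$. This yields the cone.

On the graph we have $w=|\nabla w|=\partial_tw=0$. So $D^2w=\mathbf n\otimes\mathbf n$ there, where $\mathbf n=\nabla\phi/|\nabla\phi|$. It follows that
$$\nabla w=\frac{\phi\,\nabla\phi}{|\nabla\phi|^2}+O(\phi^2),\qquad X\phi=\phi+O(\phi^2).$$
Thus $X-j$ maps smooth functions vanishing to order $j$ on the graph to functions vanishing to order $j+1$. As $w$ vanishes to order two, $\mathcal R_J$ vanishes to order $J+1$. Taylor's formula and the bounds at scale $R$ give $|\mathcal R_J|\le C_JR^2(\phi/R)^{J+1}$, which implies (4.4). ∎

We can now carry out the polynomial approximation.

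**Proof of Proposition 4.1.** Let $z_0=0$ and $L=\log(1/\delta)$. Throughout, $\delta$ is sufficiently small. Define the compact sets
$$K_\delta=K\cap\{|z|\le\delta^{30\varepsilon}\},\qquad E=\{z:\operatorname{dist}(z,K_\delta)\le\delta^4\},$$
where the distance is Euclidean. For $2\le A\le L$, let
$$D_A=\big\{(x,t):\ \delta\le\sqrt{-t}\le\delta^\varepsilon,\ \ |x|\le A\sqrt{-t},\ \ w(x,t)\ge\delta^{26\varepsilon}|t|\big\}.$$

*Step 1: a subcaloric distance.* Points of $K_\delta$ are $0$-close. Lemma 4.2 and the Lipschitz continuity of $w$ give, for $z\in E$ and $y=(x,t)\in D_L$,
$$
|w(z+y)-w(y)|\le CL^2\delta^{29\varepsilon}|t|+C\delta^4\le\tfrac12\delta^{26\varepsilon}|t| . \tag{4.5}
$$
In particular, all translates $w(z+\cdot)$ with $z\in E$ are positive in a common neighborhood of $D_L$.

For $\varphi\in C(E)$, let $[\varphi]_k$ be the uniform distance on $E$ from $\varphi$ to the polynomials of degree at most $k$. By duality,
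$$[\varphi]_k=\sup_{\nu\in\mathcal M_k}\int\varphi\,d\nu,$$
where $\mathcal M_k$ consists of the signed measures on $E$ of total variation at most one that annihilate these polynomials. Set
$$u_k(y)=[\,w(\cdot+y)\,]_k,\qquad\mathcal E_k(A)=\sup_{D_A}u_k .$$
Each $\nu\in\mathcal M_k$ has total mass zero, so
$$f_\nu(y)=\int w(z+y)\,d\nu(z)$$
is caloric near $D_L$. Also $u_k=\sup_\nu f_\nu\le C$.

Fix an integer $J\ge3/\varepsilon$. We claim that, for each fixed $k\ge4/\varepsilon$ and each fixed ratio $A/L\in(0,1]$,
$$
\mathcal E_{Jk}(A/4)\le\delta^\varepsilon\,\mathcal E_k(A)+2\delta^7 . \tag{4.6}
$$
To prove this, we estimate $u_{Jk}$ on the three parts of the parabolic boundary of $D_{A/2}$.

*Step 2: the initial slice.* If $t=-\delta^{2\varepsilon}$, then $w(y)\ge\delta^{28\varepsilon}$. By (2.1), the space-time derivatives of $w$ of order $j$ are bounded by $C_j\delta^{-28\varepsilon j}$ within Euclidean distance $c\delta^{28\varepsilon}$ of $y$. Since $|z|\le2\delta^{30\varepsilon}$ on $E$, Taylor's formula gives
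$$
u_{Jk}(y)\le u_k(y)\le C\delta^{2\varepsilon(k+1)}\le\delta^7 . \tag{4.7}
$$

*Step 3: the level surface.* Let $y=(x,t)\in D_{A/2}$ satisfy $w(y)=\delta^{26\varepsilon}|t|$. Put
$$r=|t|^{1/2},\qquad\lambda=\delta^{10\varepsilon}r,\qquad\gamma=\delta^{3\varepsilon},$$
so that $w(y)=\gamma^2\lambda^2$.

Write $z\in E$ as $z_1+z'$, with $z_1\in K_\delta$ and $|z'|\le\delta^4$. Let $\tilde y\in D_L$ have time coordinate $t$. Then $r/2\le\|\tilde y+z'\|\le2Lr$, and the time coordinate of $\tilde y+z'$ has modulus at least $r^2/2$. Since $\delta\le r\le\delta^\varepsilon$, we also have
$$(2Lr)^{2+\varepsilon}\le r^2/2,\qquad\lambda\le(r/2)^{1+9\varepsilon}.$$
Thus Lemma 4.5, with base point $z_1$, applies at $z+\tilde y$ with this $\lambda$.

For a spatial multi-index $\alpha$ with $1\le|\alpha|\le J$, define
$$a_\alpha(z)=\lambda^{|\alpha|-2}\,\partial^\alpha w(z+y),\qquad z\in E.$$
By (4.3), $|a_\alpha|\le C$ for $|\alpha|\geq2$. By (4.5) and $|\nabla w|\le C\sqrt w$, we have $|a_\alpha|\le C\gamma$ for $|\alpha|=1$.

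The cone at $y$ given by Lemma 4.5 lies in $D_A$. On this cone, for $\nu\in\mathcal M_k$ and $N\ge2$,
$$|f_\nu|\le\mathcal E_k(A),\qquad|D^Nf_\nu|\le C_N\lambda^{2-N}.$$
Take $\sigma=\delta^{\varepsilon/J}$ and $N\ge7J/\varepsilon$. On the smaller cone of height $\sigma\lambda$, the spatial Taylor polynomial of $f_\nu$ at $y$ of degree $N-1$ is bounded by $\mathcal E_k(A)+C\lambda^2\sigma^N$. By equivalence of norms on polynomials, its derivatives of order $j$ at the vertex are at most $C(\sigma\lambda)^{-j}$ times this bound. Taking the supremum over $\nu$ gives
$$
[a_\alpha]_k\le C\delta^{-\varepsilon}\big(\lambda^{-2}\mathcal E_k(A)+\delta^7\big). \tag{4.8}
$$

The polynomial $(s-2)\cdots(s-J)$ has a nonzero constant term. Hence (4.4) can be written as
$$
w(z+y)=\sum_{i=1}^{J-1}b_i\,(X^iw)(z+y)+O(\lambda^2\gamma^{J+1}),\qquad z\in E, \tag{4.9}
$$
with numerical constants $b_i$.

Each monomial in $X^iw$ has $i+1$ factors $\partial^\alpha w$, all with $|\alpha|\ge1$, and the orders add up to $2i$. Therefore at least two factors have order one. The monomial equals $\lambda^2\prod_la_{\alpha_l}$.

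Let $P_l$ be a best approximation of $a_{\alpha_l}$ of degree at most $k$. Then $\sup_E|P_l|\le2\sup_E|a_{\alpha_l}|$. We replace the factors by the $P_l$ one at a time. Each error term retains at least one factor of size $C\gamma$, so
$$\Big[\prod_la_{\alpha_l}\Big]_{Jk}\le C\gamma\max_l\,[a_{\alpha_l}]_k .$$
Together with (4.8) and (4.9), this gives
$$
u_{Jk}(y)\le C\delta^{2\varepsilon}\big(\mathcal E_k(A)+\delta^7\big)+C\delta^9\le\delta^\varepsilon\mathcal E_k(A)+\delta^7 . \tag{4.10}
$$

*Step 4: the lateral boundary and iteration.* The function
$$\Phi(x,t)=C|t|^{-n/2}\exp\Big(\frac{|x|^2}{4|t|}-\frac{A^2}{16}\Big)$$
is caloric for $t<0$. For large $C$, it dominates $u_{Jk}$ where $|x|=\frac A2\sqrt{-t}$. On $D_{A/4}$ we have
$$\Phi\le C\delta^{-n}e^{-3A^2/64}\le\delta^7,$$
because $A$ is a fixed multiple of $\log(1/\delta)$. Apply the maximum principle in $D_{A/2}$ to $f_\nu-\Phi$ for each $\nu\in\mathcal M_{Jk}$. By (4.7) and (4.10), we obtain (4.6).

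We now start from $A=L$ and $k=\lceil4/\varepsilon\rceil$, and use (4.6) $\lceil7/\varepsilon\rceil$ times. The resulting degree, again called $k$, depends only on $\varepsilon$, and $\mathcal E_k(2)\le\delta^6$. By Lemma 4.3, $y_\delta\in D_2$. So there is a polynomial $P$ of degree at most $k$ such that
$$
|U-P|\le\delta^6\quad\text{on }E,\qquad\text{where }U(z):=w(z+y_\delta). \tag{4.11}
$$

*Step 5: derivatives of $P$.* Let $z_1\in K_\delta$. Since $z_1$ is $0$-close, Lemma 4.3 and $|\nabla w|\le C\sqrt w$ give
$$c\delta^2\le U(z_1)\le C\delta^2,\qquad|\nabla U(z_1)|\le C\delta,\qquad|\partial_tU(z_1)|\ge c\delta^\varepsilon .$$
The ball $\{|z-z_1|\le\delta^4\}$ lies in $E$. By (2.1), the second space-time derivatives of $U$ are at most $C\delta^{-2}$ on this ball. Hence, by (4.11), $P$ differs there by at most $C\delta^6$ from the first order Taylor polynomial of $U$ at $z_1$.

This difference is a polynomial of degree at most $k$, so its first derivatives at $z_1$ are at most $C\delta^2$. The required bounds for $P$ follow. ∎

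## 5. Covering and dimension estimates

### 5.1. Covering estimates

The next lemma is a simple case of the quantitative Sard theory for polynomials [Y]. We include its short proof.

**Lemma 5.1.** *Let $P(x,t)$ have degree at most $k$, let $a,b>0$, and put*
$$S=\{z:\ |z|\le1,\ |P|\le a,\ |\nabla P|\le a,\ |\partial_tP|\ge b\}.$$
*Then $\pi(S)$ is covered by at most $C(n,k)$ intervals of length $2(n+1)a/b$.*

*Proof.* Regard $a$, $b$ and the coefficients of $P$ as parameters. By semialgebraic choice and cell decomposition with parameters [D], $\pi(S)$ is the union of at most $C(n,k)$ points and open intervals with the following property. On each interval $I$ there is a $C^1$ curve $(x(t),t)\in S$ along which $x_1,\dots,x_n$ and $P$ are monotone. Therefore
$$b|I|\le\int_I\Big|\frac d{dt}P(x(t),t)\Big|\,dt+a\int_I|x'(t)|\,dt\le2a+2na .\qquad∎$$

**Proof of Theorem 2.3.** Cover $K$ by at most $C\delta^{-30(n+1)\varepsilon}$ Euclidean balls of radius $\delta^{30\varepsilon}$ centered on $K$. In each ball, take the polynomial given by Proposition 4.1. After a translation, apply Lemma 5.1 with $a=C\delta$ and $b=c\delta^\varepsilon$. The degree does not depend on $\delta$, so each ball contributes a bounded number of intervals of length $C\delta^{1-\varepsilon}$. ∎

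### 5.2. Dimension of the singular times

If $K$ is admissible, Theorem 2.3 bounds the upper Minkowski dimension of $\pi(K)$ by $30(n+1)\varepsilon/(1-\varepsilon)$ for every small $\varepsilon$. This dimension is therefore zero, and it remains to check admissibility.

**Proof of Theorem 1.1.** Let $\lambda_2(z)$ be the second largest eigenvalue of $A_z$, with $\lambda_2=0$ if $n=1$. The function $\max\{m_z,\lambda_2(z)/2\}$ is continuous on $\Sigma$. It vanishes only if $p_z=\frac12(x\cdot e)^2$ for a unit vector $e$, which Proposition 3.1 excludes. Hence it has a positive minimum on each compact $K\subset\Sigma$, and $K$ is admissible.

The set $\Sigma$ is a countable union of compact sets, so $\dim_{\mathcal H}\pi(\Sigma)=0$. Smoothness at the other times follows from parts 2) and 4) of Lemma 2.1. ∎

**Proof of Theorem 1.2.** Since $m_z$ is continuous, every compact subset of $\Sigma_+$ satisfies (A) for some $c_*>0$ and is admissible. The set $\Sigma_+$ is relatively open in $\Sigma$, so it is a countable union of such compact sets. ∎
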